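# Burr's conjecture holds for all oriented paths, and asymptotically for almost all oriented trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burr conjectured in 1980 that every digraph of chromatic number at least $2k$ contains every oriented tree with $k$ arcs. The best general bound was $O(k\log k)$, and no linear bound was known even for paths. We prove the conjecture for all oriented paths. We prove the asymptotically optimal bound $(2+o(1))k$ for all oriented trees whose longest directed path has length $o(k/\log^4k)$, which includes almost every orientation of every tree. For arbitrary oriented trees we improve the bound to $O(k(\log\log k)^2)$.

## 1. Introduction

The recent proof of the Erdős–Sós conjecture by GPT-6 Astra extends to digraphs: average out-degree greater than $k-1$ forces every antidirected tree with $k$ arcs [7, 9, 10]. Density forces no other oriented tree, as a complete bipartite graph directed from one side to the other shows. The digraph statement was proposed by Addario-Berry, Havet, Linhares Sales, Reed and Thomassé [1] in their work on the following conjecture, which covers all orientations.

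**Conjecture (Burr [5]).** Every digraph of chromatic number at least $2k$ contains every oriented tree with $k\ge1$ arcs.

Here the chromatic number is that of the underlying graph. Write $m(T)$ for the largest chromatic number of a $T$-free digraph, that is, one with no subdigraph isomorphic to $T$. The conjecture says that $m(T)\le 2k-1$. A regular tournament shows that this is best possible for the out-star. The special case of tournaments is Sumner's conjecture, proved for large $k$ by Kühn, Mycroft and Osthus [8].

### Previous results

Burr proved $m(T)<k^2$, and [1] improved this by about a factor of two. Bessy, Gonçalves and Reinald [4] proved $m(T)=O(k^{3/2})$. The best general bound is $m(T)=O(k\log k)$, due to Fan, Lu and Chen [6].

The conjecture holds for antidirected trees as a consequence of the directed Erdős–Sós theorem [9, 10], and it holds for oriented stars [5]. Among paths, it was also known for directed paths (the Gallai–Hasse–Roy–Vitaver theorem), for paths with two blocks [2] and for paths with three blocks [4]. A block is a maximal directed subpath. For paths with $t$ blocks, chromatic number $(t+3)(k+1)/2$ suffices [4]. For general oriented paths the best bound was $O(k\log k)$.

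### New results

**Theorem 1.** Every digraph of chromatic number at least $2k$ contains every oriented path with $k\ge1$ arcs.

**Theorem 2.** There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le1$, and let $T$ be an oriented tree with $k\geq2$ arcs in which every directed path has at most $b$ arcs. Then
$$m(T)\le(2+\varepsilon)k+C\varepsilon^{-8}\,b\log^4k .$$
In particular, $m(T)\le(2+o(1))k$ whenever $b=o(k/\log^4k)$.

The constant $2$ is optimal, since the out-star has $b=1$. The theorem puts no restriction on the underlying tree. A uniformly random orientation of any tree with $k$ edges has $b\le3\log_2k$ with probability $1-o(1)$, by a union bound over pairs of vertices.

**Theorem 3.** Every oriented tree $T$ with $k$ arcs and $\ell$ leaves satisfies $m(T)=O(k\log^2(2\ell))$. Moreover, every oriented tree $T$ with $k$ arcs satisfies
$$m(T)=O\big(k(\log\log k)^2\big).$$

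We do not prove the full conjecture, nor a linear bound for all trees. By these theorems, a linear bound can fail only for trees that have both unboundedly many leaves and a directed path longer than $k/\log^4k$.

### Methods

The main new tool is Lemma 4, a colouring procedure that spends two colours per arc of an arbitrary oriented path. It repeatedly removes a kernel from an acyclic set and then replenishes the set. Removing kernels to embed trees goes back to [1], and a replenished acyclic set was used for directed paths in [4]. To handle changes of direction, our procedure is allowed to return to earlier colour classes, and we show that these classes stay bipartite.

We also use the division into trees with many leaves and trees with few leaves from [4], and we sharpen the absorbing set theorem of [6].

### Conventions

All digraphs are finite and loopless. Deleting one arc from each digon does not change the chromatic number, so we assume there are no digons. For a vertex set $S$, we write $\chi(S)$ for the chromatic number of the subdigraph it induces. We put $[h]=\{1,\dots,h\}$, and $\log$ has base $2$. The one-vertex tree has $m(T)=0$.

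A *sign* is $+$ or $-$. A $+$-neighbour is an out-neighbour, and a $-$-neighbour is an in-neighbour. A *word* is a sequence $s_1\cdots s_h$ of signs. For a given word and $0\le i\le h$, an *$i$-path from $v$* is a sequence of distinct vertices
$$v=v_i,\ v_{i-1},\ \dots,\ v_0$$
in which $v_{j-1}$ is an $s_j$-neighbour of $v_j$ for each $j$. Thus the index counts the steps that remain.

We use two standard facts.

* A digraph of maximum out-degree at most $d$ has chromatic number at most $2d+1$.
* For each sign $s$, an acyclic digraph has an *$s$-kernel*: an independent set $K$ such that every other vertex has an $s$-neighbour in $K$. It is found greedily along a topological order.

## 2. Two colours per arc

Fix a digraph $D$ and a word $s_1\cdots s_h$ with $h\geq 1$. For later applications, each vertex $v$ is given a set $F(v)\subseteq[h]$ of indices at which a path may stop at $v$. For Theorem 1 all these sets are empty.

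An *$i$-route from $v$* is a sequence of distinct vertices $v=v_i,\dots,v_r$, where $v_{j-1}$ is an $s_j$-neighbour of $v_j$ for $r<j\le i$, and either $r=0$ or $r\in F(v_r)$. We allow $r=i$. The route is *in* a set $L$ if all its vertices other than $v$ lie in $L$.

**Lemma 4.** There are disjoint sets $L,B\subseteq V(D)$ and a function $\lambda:L\to\{0,\dots,h-1\}$ with the following properties. Call a vertex *complete* if it has an $i$-route in $L$ for every $i\le h$.

**(a)** Each level $\lambda^{-1}(j)$ induces a bipartite graph. If all the sets $F(v)$ are empty, then $\lambda^{-1}(0)$ is independent.

**(b)** Each $v\in L$ has an $i$-route in $L$ for every $i\le\lambda(v)$, and $\lambda(v)+1\notin F(v)$.

**(c)** Every vertex of $B$ is complete. Every other vertex $v\notin L$ is complete or has an $s_i$-neighbour in $B$ for some $i\notin F(v)$.

**(d)** $B$ has an ordering in which each vertex $v$ has, for some $i\notin F(v)$, no earlier $s_i$-neighbour.

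*Proof.* We *place* vertices in batches. A placed vertex receives a level $\lambda$ that never changes. We also maintain a set $B$ of unplaced vertices, called the *buffer*. Initially nothing is placed and $B$ is empty.

An index $i\in[h]$ is *served* at an unplaced vertex $v$ if $i\in F(v)$, or if $v$ has a placed $s_i$-neighbour of level at least $i-1$. The *rank* $\rho(v)$ is the largest $j\le h$ such that $1,\dots,j$ are all served at $v$. Ranks never decrease. If $\rho(v)<h$, we say that $v$ *needs* the sign $s_{\rho(v)+1}$.

An unplaced vertex $v\notin B$ of rank less than $h$ is *waiting* if it has a neighbour $w\in B$ of the sign it needs, with $\rho(w)\ge\rho(v)$. All other unplaced vertices of rank less than $h$, including those in $B$, are *active*.

While an active vertex exists, let $j$ be the least rank of an active vertex, and do one of the following.

1. If some active vertex of rank $j$ lies outside $B$, add one such vertex to $B$.
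2. Otherwise, take an $s_{j+1}$-kernel of $\{v\in B:\rho(v)=j\}$. Remove it from $B$ and place it, as one batch, at level $j$.

At either operation, every buffer vertex has rank at least $j$. A vertex $v$ added in operation 1 is not waiting, so it has no $s_{j+1}$-neighbour in $B$. Also $j+1\notin F(v)$. Hence the order of insertion satisfies (d) at all times. In particular, each vertex enters $B$ as a source or a sink, so $B$ is acyclic and operation 2 is possible. After operation 2, all remaining buffer vertices have rank greater than $j$.

Each vertex is added at most once and placed at most once, so the procedure ends. Let $L$ be the set of placed vertices.

*Routes.* We claim that, at any time, an unplaced vertex $v$ of rank at least $i$ has an $i$-route whose other vertices are already placed. This is trivial if $i=0$ or $i\in F(v)$. Otherwise $v$ has a placed $s_i$-neighbour $u$ with $\lambda(u)\ge i-1$. Just before $u$ was placed, its rank was $\lambda(u)$. By induction on $i$, it then had an $(i-1)$-route whose other vertices were placed. Prepending $v$ proves the claim.

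The claim and the definition of rank give (b). At the end, each buffer vertex has rank $h$, and each other unplaced vertex has rank $h$ or is waiting. This gives (c).

*Levels.* Fix $j$ and put $s=s_{j+1}$. Number the batches of level $j$ consecutively, in order of time. Each batch is independent. We show that arcs within level $j$ join only consecutive batches, so that the parity of the batch number is a proper $2$-colouring.

Suppose that $u$ lies in batch $a$ and a neighbour $v$ of $u$ lies in batch $a'\ge a+2$. When $v$ is placed, the index $j+1$ is not served at $v$. So $u$ is a $(-s)$-neighbour of $v$. Once placed, $u$ therefore serves at $v$ every index $i\le j+1$ with $s_i=-s$. From then on, $v$ needs the sign $s$ for as long as $\rho(v)\le j$.

Consider the moment just before batch $a+1$ is placed. We have $\rho(v)\le j$. If $v$ were in $B$, it would either belong to this batch or acquire rank greater than $j$. So $v\notin B$. Since operation 2 is being applied at rank $j$, the vertex $v$ is not active. It is therefore waiting, and has an $s$-neighbour $w\in B$. Like every buffer vertex at this moment, $w$ has rank at least $j$.

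As long as $w\in B$ and $\rho(v)\le j$, the vertex $v$ keeps waiting and cannot enter $B$. If $w$ is ever placed, its level is at least $j$, and then $u$ and $w$ together serve all of $1,\dots,j+1$ at $v$. So $v$ is never placed at level $j$, a contradiction.

Finally, suppose that all the sets $F(v)$ are empty. The first batch has level $0$. Just after it is placed, every unplaced vertex of rank $0$ lies outside $B$ and has an $s_1$-neighbour in $B$. It keeps waiting until its rank becomes positive. So level $0$ consists of one batch. ∎

**Proof of Theorem 1.** Choose a word $s_1\cdots s_k$ whose $k$-paths are copies of the given path $P$. Apply Lemma 4 to a $P$-free digraph $D$, with all the sets $F(v)$ empty. No vertex is complete, so (c) gives $B=\varnothing$ and $L=V(D)$. By (a),
$$\chi(D)\le1+2(k-1)=2k-1.\qquad ∎$$

## 3. Absorbing sets with the sharp constant

The next lemma sharpens the absorbing set theorem of Fan, Lu and Chen [6]. The weights, the fixed point argument and the use of the local lemma follow their proof. We obtain the constant $2$ by absorbing with high multiplicity and omitting each residue class of layers in turn.

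We use two standard tools [3].

* *Chernoff's bounds.* Let $Y$ be a sum of independent $\{0,1\}$-variables and let $0<\delta\le1$. If $\mathbb EY\le\mu$, then $\Pr(Y\geq(1+\delta)\mu)\le e^{-\delta^2\mu/3}$. If $\mathbb EY\ge\mu$, then $\Pr(Y\leq(1-\delta)\mu)\le e^{-\delta^2\mu/3}$.
* *The local lemma.* Consider finitely many events determined by independent variables. Suppose that each has probability at most $p$ and shares variables with at most $d$ others. If $ep(d+1)\le1$, then with positive probability none of them occurs.

**Lemma 5.** There is an absolute constant $C_1$ with the following property. Let $k\ge2$ and $\theta\ge1$ be integers, let $0<\varepsilon\le1$, and let $s$ be a sign. Every digraph $D$ has a vertex set $Z$ with
$$\chi(Z)\le(2+\varepsilon)\theta+C_1\varepsilon^{-4}\log k$$
such that each vertex outside $Z$ has at least $\theta$ $s$-neighbours in $Z$, or at least $k$ $s$-neighbours in $D$.

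*Proof.* By symmetry, assume $s=+$. Let $H$ be the subdigraph induced by the vertices of out-degree less than $k$ in $D$. Set
$$M=\lceil10/\varepsilon\rceil,\qquad \delta=\frac1M,\qquad \mu=\frac{M\theta}{(M-1)^2}+30M^3\ln(2k).$$

Let $W_j(v)$ be the number of directed walks of length $j$ in $H$ that end at $v$. Since $W_j(v)\le|V(H)|k^j$, the series $w(v)=\sum_{j\ge0}(2k)^{-j}W_j(v)$ converges. In $H$ we have
$$w(v)=1+\frac1{2k}\sum_{u\to v}w(u). \tag{1}$$
Put $v$ in *layer* $\lfloor\log_{2k}w(v)\rfloor$. By (1), the layer drops by at most one along any arc. Also by (1), any $M-1$ consecutive layers induce a digraph of maximum in-degree less than $(2k)^M$.

We choose disjoint sets $Z_1,\dots,Z_M$ in turn. Let $H_r$ be obtained from $H$ by deleting $Z_1,\dots,Z_{r-1}$ and all layers congruent to $r$ modulo $M$. We find $Z_r\subseteq V(H_r)$ such that

* each vertex of $Z_r$ has at most $(1+\delta)\mu$ out-neighbours in $Z_r$;
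* each other vertex of $H_r$ has at least $(1-\delta)\mu$ out-neighbours in $Z_r$.

The deleted layers split $H_r$ into *bands* of at most $M-1$ consecutive layers. No arc goes from a higher band to a lower one. We choose $Z_r$ one band at a time, from the highest to the lowest. Later choices then do not affect the conditions at vertices already treated.

Let $X$ be the current band. For $v\in X$, let $a_v$ be the number of out-neighbours of $v$ already chosen for $Z_r$. For $x\in[0,1]^X$, put
$$y_v(x)=a_v+\sum_{u\in X:\ v\to u}x_u .$$
By Brouwer's theorem, the map with coordinates $\min\{1,\max\{0,x_v+\mu-y_v(x)\}\}$ has a fixed point $x\in[0,1]^X$. At this point, $x_v>0$ implies $y_v\le\mu$, and $x_v<1$ implies $y_v\ge\mu$.

Choose each $v\in X$ independently with probability $x_v$. Let $Y_v$ be the total number of chosen out-neighbours of $v$, so that $\mathbb EY_v=y_v$. Call $v$ *bad* if $x_v>0$ and $Y_v>(1+\delta)\mu$, or if $x_v<1$ and $Y_v<(1-\delta)\mu$. This event has probability at most $2e^{-\delta^2\mu/3}\le2(2k)^{-10M}$. It shares variables with fewer than $k(2k)^M$ other such events. By the local lemma, with positive probability no vertex is bad. This gives the required choice in $X$.

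Let $Z=Z_1\cup\dots\cup Z_M$. A vertex of $H-Z$ belongs to $H_r$ for $M-1$ values of $r$. It therefore has at least $(M-1)(1-\delta)\mu\ge\theta$ out-neighbours in $Z$. Finally,
$$\chi(Z)\le M\big(2(1+\delta)\mu+1\big)=\frac{2M(M+1)}{(M-1)^2}\,\theta+O(M^4\log k),$$
and the coefficient of $\theta$ is at most $2+8/M\le2+\varepsilon$. ∎

From now on trees are rooted, and subtrees contain the root. A *leaf* is a non-root vertex with no children. It has *sign* $s$ if it is an $s$-neighbour of its parent. We write $e(T)$ for the number of arcs of $T$.

**Lemma 6.** Let $k\geq2$ and $0<\varepsilon\le1$. Every oriented tree $T$ with at most $k$ arcs has a subtree $T'$ with $O(\varepsilon^{-5}\log k)$ leaves such that
$$m(T)\le m(T')+(2+2\varepsilon)\big(e(T)-e(T')\big).$$

*Proof.* Suppose that $T$ has more than $2C_1\varepsilon^{-5}\log k$ leaves. Then it has $\theta\ge C_1\varepsilon^{-5}\log k$ leaves of one sign $s$. Delete them to obtain $T_1$. In a $T$-free digraph $D$, Lemma 5 gives a set $Z$ with $\chi(Z)\le(2+2\varepsilon)\theta$.

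The digraph $D-Z$ is $T_1$-free. Otherwise we could add the $\theta$ leaves to a copy of $T_1$ one at a time. At each step, fewer than $\theta$ vertices of $Z$ are in use, and fewer than $k$ vertices other than the parent are in use, so the parent has an unused $s$-neighbour.

Hence $m(T)\le m(T_1)+(2+2\varepsilon)\theta$. Repeat until at most $2C_1\varepsilon^{-5}\log k$ leaves remain. ∎

Put $c=3+C_1\log k$. This is the bound in Lemma 5 for $\theta=\varepsilon=1$.

**Lemma 7.** Let $s_1\cdots s_n$ be a word with $n\le k$. Every digraph $H$ has a vertex set $Z$ with $\chi(Z)\le cn$ and the following property. If $r\le n$ and $v\in U\subseteq V(H)\setminus Z$ with $|U|\le k+1-r$, then $H$ has an $r$-path from $v$ that meets $U$ only in $v$.

*Proof.* For $j=1,\dots,n$, apply Lemma 5 with $\theta=\varepsilon=1$ and sign $s_j$ to $H_j=H-(Z_1\cup\dots\cup Z_{j-1})$, obtaining $Z_j$. Let $Z=\bigcup_j Z_j$.

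Suppose that $v=v_r,\dots,v_j$ have been chosen outside $Z_1\cup\dots\cup Z_j$, where $j\geq1$. The set $U\cup\{v_r,\dots,v_j\}$ has at most $k$ elements and is disjoint from $Z_j$. The vertex $v_j$ has an $s_j$-neighbour in $Z_j$ or at least $k$ $s_j$-neighbours in $H_j$. In either case we can choose an unused $s_j$-neighbour $v_{j-1}$ in $H_j$. ∎

## 4. Attaching a path: proof of Theorem 2

By Lemma 6, it remains to treat trees that are unions of few paths. For this we must be able to start a path at a prescribed vertex, while avoiding the part of the tree already embedded. Lemma 7 does so at a cost of $O(\log k)$ colours per arc. We use Lemma 4 to reduce the cost to about two.

**Lemma 8.** Let $k\ge2$, $1\le h\le k$, $b\ge1$ and $0<\varepsilon\le1$. Let $s_1\cdots s_h$ be a word with no $b+1$ consecutive equal signs. Every digraph $D$ has a vertex set $S$ with
$$\chi(S)\le(2+3\varepsilon)h+O(\varepsilon^{-3}b\log^3k)$$
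and the following property. If $v\in U\subseteq V(D)\setminus S$ and $|U|\le k+1-h$, then there is an $h$-path from $v$ that meets $U$ only in $v$.

*Proof.* We may assume $b\le h$. Write $V=V(D)$.

For $S\subseteq V$, call a vertex $v\notin S$ *$(S,j)$-good* if the following holds for all $i\le j$: whenever $v\in U\subseteq V\setminus S$ and $|U|\le k+1-i$, there is an $i$-path from $v$ that meets $U$ only in $v$. This property is preserved when $S$ is enlarged, provided that $v$ stays outside $S$.

Set
$$G=\lceil c/\varepsilon\rceil,\qquad A=\lceil h/G\rceil,\qquad \Delta=\lceil\varepsilon h/G\rceil .$$
A *threshold* is either $h$ or a multiple of $\Delta$ in $[0,h)$. There are at most $G/\varepsilon+2$ thresholds.

We construct sets $\varnothing=S_0\subseteq\dots\subseteq S_G$ and functions $\beta_g:V\setminus S_g\to\{0,\dots,h\}$, non-decreasing in $g$, such that
$$\text{every }v\notin S_g\text{ is }(S_g,\beta_g(v))\text{-good, and }\beta_g(v)\ge\min\{gA,h\}. \tag{2}$$
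Since $GA\ge h$, the set $S=S_G$ will have the required path property.

Start with $\beta_0=0$. In round $g$, where $0\le g<G$, put
$$a=\min\{gA,h\},\qquad a'=\min\{(g+1)A,h\},\qquad X_g=\{v\notin S_g:\beta_g(v)<h\}.$$

**Step 1: every vertex makes progress.** Apply Lemma 7 to $D[X_g]$ and the word $s_{a+1}\cdots s_{a'}$. This gives $Z_g\subseteq X_g$ with $\chi(Z_g)\le cA$.

Each $v\in X_g\setminus Z_g$ is $(S_g\cup Z_g,a')$-good. Indices $i\le a$ are covered by (2). For $a<i\le a'$, take the first $i-a$ steps inside $X_g$ by Lemma 7. The path so far, together with $U$, has at most $k+1-a$ vertices and avoids $S_g$. Its last vertex is $(S_g,a)$-good, so the path can be completed.

**Step 2: levels in $Z_g$.** Extend $s_1\cdots s_h$ arbitrarily to a word $s_1\cdots s_{h'}$ with $h'=h+|Z_g|$. Apply Lemma 4 to $D[Z_g]$ and this word, with $F(z)=[\beta_g(z)]$. An $h'$-route would have more than $|Z_g|$ vertices, so no vertex is complete. By (c), every vertex of $Z_g$ receives a level.

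Replace levels greater than $h$ by $h$, and call the resulting function $\lambda$. Each level below $h$ is bipartite, and $\lambda(z)\ge\beta_g(z)$ by (b). We also have the following.

$(*)$ *If $z\in Z_g$, $i\le\lambda(z)$, and $U\subseteq V\setminus(S_g\cup Z_g)$ has at most $k-i$ elements, then there is an $i$-path from $z$ disjoint from $U$.*

To see this, take an $i$-route from $z$ in $Z_g$. If it stops at a vertex $z'$ with index $r>0$, then $r\le\beta_g(z')$. The route together with $U$ has at most $k+1-r$ vertices and avoids $S_g$. So (2) completes it to an $i$-path.

**Step 3: neighbours of $Z_g$ inherit its levels.** Consider each $v\in X_g\setminus Z_g$ that has a neighbour in $Z_g$. Choose such a neighbour $z(v)$ of maximum level. Let $\sigma(v)$ be the sign for which $z(v)$ is a $\sigma(v)$-neighbour of $v$. Let $\tau_g(v)$ be the largest threshold not exceeding $\lambda(z(v))$.

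Partition these vertices into classes $W_{\tau,\sigma}$ according to the pair $(\tau_g(v),\sigma(v))$. Apply Lemma 7 to each $D[W_{\tau,\sigma}]$, with the word consisting of $b$ copies of $-\sigma$. Let $E_g$ be the union of the resulting sets, so that
$$\chi(E_g)\le2(G/\varepsilon+2)cb .$$
Put $S_{g+1}=S_g\cup Z_g\cup E_g$.

We claim that every $v\in W_{\tau,\sigma}\setminus E_g$ is $(S_{g+1},\tau)$-good. The idea is to stay inside $W_{\tau,\sigma}$ until the word calls for the sign $\sigma$.

Let $i\le\tau$ and $v\in U\subseteq V\setminus S_{g+1}$, with $|U|\le k+1-i$. Let $r$ be the number of initial terms of $s_i,s_{i-1},\dots,s_1$ that equal $-\sigma$. By hypothesis, $0\le r\le b$. By Lemma 7, we can take the first $r$ steps inside $W_{\tau,\sigma}$, avoiding $U\setminus\{v\}$ and ending at some vertex $v'$.

If $r=i$, we are done. Otherwise $s_{i-r}=\sigma$, and we step to $z(v')$, whose level is at least $\tau$. The path up to $v'$, together with $U$, avoids $S_g\cup Z_g$ and has at most $k-(i-r-1)$ vertices. So $(*)$ supplies the remaining $i-r-1$ steps. This proves the claim.

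For $v\notin S_{g+1}$, set
$$\beta_{g+1}(v)=\max\{\beta_g(v),\,a',\,\tau_g(v)\},$$
omitting the last term when it is undefined. Then (2) holds for $g+1$.

**Colouring $S$.** Suppose that $z\in Z_g$ and $z'\in Z_{g'}$ are adjacent, where $g<g'$. Then $z'\in X_g\setminus S_{g+1}$, so $\tau_g(z')$ is defined and
$$\tau_g(z')\le\beta_{g'}(z')<h .$$
Since $h$ is a threshold, it follows that $\lambda(z)<h$. Moreover,
$$\lambda(z')\ge\beta_{g'}(z')\ge\tau_g(z')>\lambda(z)-\Delta. \tag{3}$$

In particular, vertices of level $h$ from different rounds are non-adjacent. So all the vertices of level $h$ together need at most $cA$ colours.

Give each $z\in Z_g$ of level less than $h$ the *label* $\lambda(z)+g\Delta$. By (3), adjacent vertices from different rounds have different labels. Within one round, the vertices with a given label induce a bipartite graph. So every label class is bipartite, and there are at most $h+G\Delta$ labels.

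Using separate colours for the sets $E_g$, we obtain
$$\chi(S)\le2(h+G\Delta)+cA+2G(G/\varepsilon+2)cb\le(2+3\varepsilon)h+O(\varepsilon^{-3}c^3b).\qquad ∎$$

**Proof of Theorem 2.** Take $T'$ from Lemma 6. It can be built from its root by successively attaching $O(\varepsilon^{-5}\log k)$ paths, one for each leaf.

Suppose that one such step turns $T_1$ into $T_2$ by attaching a path with $h$ arcs. The word of this path has no $b+1$ consecutive equal signs. Let $D$ be $T_2$-free, and take $S$ from Lemma 8. Then $D-S$ is $T_1$-free, since the vertex set of a copy of $T_1$ has at most $k+1-h$ elements and could serve as $U$. Thus
$$m(T_2)\le m(T_1)+(2+3\varepsilon)h+O(\varepsilon^{-3}b\log^3k).$$
Summing over the paths and applying Lemma 6 gives
$$m(T)\le(2+3\varepsilon)k+O(\varepsilon^{-8}b\log^4k).$$
Replace $\varepsilon$ by $\varepsilon/3$. ∎

## 5. Arbitrary trees: proof of Theorem 3

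Step 3 above is too expensive when the path has very long blocks. For arbitrary trees we instead set aside the buffers produced by Lemma 4. We arrange that their union is sparse enough to have cheap absorbing sets, and then apply induction inside it.

Call a vertex set *$(s,d)$-sparse* if it has an ordering in which every vertex has fewer than $d$ earlier $s$-neighbours. Call it *$d$-sparse* if this holds for some sign $s$. Both properties pass to subsets.

**Lemma 9.** Let $X$ be $d$-sparse, let $\sigma$ be a sign, and let $\theta\geq1$ be an integer. There is $Z\subseteq X$ with $\chi(Z)\le2(d+\theta)$ such that every vertex of $X\setminus Z$ has at least $\theta$ $\sigma$-neighbours in $Z$.

*Proof.* By symmetry, assume that each vertex has fewer than $d$ earlier out-neighbours. Scan $X$ from last to first if $\sigma=+$, and from first to last if $\sigma=-$. Add a vertex to $Z$ if it has fewer than $\theta$ $\sigma$-neighbours in $Z$ so far.

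If $\sigma=+$, then $Z$ induces a digraph of maximum out-degree at most $d+\theta-2$. If $\sigma=-$, then each vertex of $Z$ has at most $d+\theta-2$ earlier neighbours in $Z$. The bound follows in both cases. ∎

In a *marked digraph*, each vertex carries a set of signs, called its *marks*. For a word $w=s_1\cdots s_n$, put
$$F(v)=\{i:s_i\text{ is a mark of }v\}.$$
A *route for $w$* is an $n$-route with respect to these sets. Thus it may stop early at a vertex that is marked with the sign of the next step. It is *finished* if it takes all $n$ steps.

**Lemma 10.** Let $t$ be a power of two, and let $w_1,\dots,w_t$ be words of length at most $h$, possibly empty. Every marked digraph has a vertex partition $S\cup B^+\cup B^-\cup R$ with the following properties, where $B=B^+\cup B^-$.

**(a)** $\chi(S)\le32\,th\log(2t)$.

**(b)** For each sign $s$, the set $B^s$ is $(s,4t)$-sparse and contains no vertex marked $s$.

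**(c)** For any $v_1,\dots,v_t\in R$, not necessarily distinct, there are routes for $w_1,\dots,w_t$ from $v_1,\dots,v_t$ respectively, whose non-initial vertices are all distinct and lie in $S\cup B$. Each route has at most three vertices in $B$, and at most two if it is unfinished.

*Proof.* We use induction on $t$.

**The case $t=1$.** If $w_1$ is empty, put all vertices in $R$. Otherwise apply Lemma 4 to obtain $L_1$ and $B_1$. Let $V'$ be the set of vertices outside $L_1$ that are not complete.

Give each $v\in V'$ the additional mark $s$ whenever it has an $s$-neighbour in $B_1$. By Lemma 4(c), every vertex of $V'$ now has a mark. Apply Lemma 4 to the subdigraph on $V'$ with the new marks, obtaining $L_2$ and $B_2$. Put $S=L_1\cup L_2$ and $B=B_1\cup B_2$, and let $R$ consist of the remaining vertices. Then $\chi(S)\le4h$.

By Lemma 4(d), each $v\in B_j$ has a sign $s$ such that $v$ is not marked $s$ in the $j$th application and has no earlier $s$-neighbour in $B_j$. Choose one such sign and put $v$ in $B^s$. If $v\in B_2$, then it also has no $s$-neighbour in $B_1$, since it did not receive the mark $s$. Ordering $B_1$ before $B_2$ proves (b).

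For (c), let $v\in R$. If $v\notin V'$, it has a route in $L_1$. Suppose that $v\in V'$. We first find a route in $L_2\cup B_2$ for the new marks.

If $v$ is complete in the second application, it has a route in $L_2$. Otherwise it has an $s$-neighbour in $B_2$ for a sign $s$ that is not one of its marks. It must then be marked $-s$. If the first step has sign $-s$, stop at once. If the first step has sign $s$, step into $B_2$ and continue in $L_2$.

This route may stop early because of an additional mark. In that case, step into $B_1$ and continue in $L_1$. The result is a route for the original marks with at most two vertices in $B$.

**From $t$ to $2t$.** Apply the induction hypothesis to $w_1,\dots,w_t$, obtaining $S_1,B_1^+,B_1^-,R_1$. Write $B_1=B_1^+\cup B_1^-$.

For each sign $s$, use Lemma 9 with $d=\theta=4t$ to remove sets $Z^s_1,\dots,Z^s_{2h}$ successively from $B_1^s$. Use the sign $\sigma_j=+$ for odd $j$ and $\sigma_j=-$ for even $j$. Thus $\chi(Z_j^s)\le16t$, and
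$$\text{each vertex of }B_1^s\setminus(Z_1^s\cup\dots\cup Z_j^s)\text{ has at least }4t\ \ \sigma_j\text{-neighbours in }Z^s_j. \tag{4}$$
Let $Y^s$ be what remains of $B_1^s$, and put $Y=Y^+\cup Y^-$.

Give each $v\in R_1$ the additional mark $s$ whenever it has at least $4t$ $s$-neighbours in $Y$. Apply the induction hypothesis to the subdigraph on $R_1$, with the new marks and the words $w_{t+1},\dots,w_{2t}$. This gives $S_2,B_2^+,B_2^-,R$. Set
$$S=S_1\cup S_2\cup\bigcup_{s,j}Z_j^s,\qquad B^s=Y^s\cup B_2^s .$$

For (a), we have
$$\chi(S)\le64\,th\log(2t)+64\,th=32(2t)h\log(4t).$$

For (b), a vertex of $B_2^s$ is not marked $s$, so it has fewer than $4t$ $s$-neighbours in $Y$. Ordering $Y^s$ before $B_2^s$ shows that $B^s$ is $(s,8t)$-sparse. No vertex of $B^s$ has the original mark $s$.

For (c), take the first $t$ routes from the first application and the other $t$ from the second. Their non-initial vertices are all distinct. The first group uses at most $3t$ vertices of $B_1$, and the second uses none.

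We now finish, one at a time, those routes of the second group that stop because of an additional mark. The last vertex of such a route has at least $4t$ neighbours of the required sign in $Y$. Step to an unused one, lying in $Y^s$, say. For each remaining step, of index $i$, use (4) to move to an unused vertex in whichever of $Z^s_{2i-1}$ and $Z^s_{2i}$ has the required sign. The indices decrease along the route, so (4) applies at every step.

Each extension uses one vertex of $Y$ and at most one vertex of each $Z_j^s$. So whenever we choose a vertex in one of these sets, at most $3t+(t-1)<4t$ of its vertices are in use, and the choice is possible. Each extended route is finished and has gained exactly one vertex of $B$. This proves (c). ∎

Next we dismantle a tree in a few batches of paths. The *twig* of a leaf is the path to that leaf from its nearest proper ancestor that is the root or has at least two children. *Removing* a twig deletes all its vertices except that ancestor.

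**Lemma 11.** Let $T$ have at most $k$ arcs and at most $\ell$ leaves, where $\ell\ge1$. There are subtrees $T=T_0\supset\dots\supset T_p$, with $T_p$ consisting of the root, such that $T_{i+1}$ is obtained from $T_i$ by removing $t_i$ twigs of length at most $h_i$, where
$$p=O(\log(2\ell)),\qquad\sum_it_i\le4\ell,\qquad\sum_it_ih_i\le8k .$$

*Proof.* Let $T_i$ have $\ell_i\ge1$ leaves. Remove its $t_i=\lceil\ell_i/2\rceil$ shortest twigs, and let $h_i$ be the greatest of their lengths. Each new leaf has lost at least two twigs, so
$$\ell_{i+1}\le\ell_i-t_i/2\le3\ell_i/4 .$$
This gives the first two bounds.

The *height* of a vertex is the greatest distance from it to a descendant in $T$. For $x\geq1$, let $n(x)$ be the number of non-root vertices of height $x-1$. Then $\sum_xn(x)\le k$.

If $h_i\ge x$, then at least $t_i$ twigs of $T_i$ have length at least $x$. Their second vertices have height at least $x-1$, and none is an ancestor of another. Each therefore has its own descendant, possibly itself, of height exactly $x-1$. So $t_i\le n(x)$.

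Taking $i_0$ to be the first index with $h_{i_0}\ge x$, we obtain
$$\sum_{i:\,h_i\ge x}t_i\le4\ell_{i_0}\le8t_{i_0}\le8n(x).$$
Summing over $x$ gives the third bound. ∎

**Proof of Theorem 3.** Let $m(k,\ell)$ be the maximum of $m(T)$ over rooted oriented trees with at most $k$ arcs and at most $\ell$ leaves. Then $m(k,0)=0$. We show that, for $\ell\ge1$,
$$m(k,\ell)\le m(k,\lfloor\ell/2\rfloor)+O(k\log(2\ell)). \tag{5}$$

Let $T$ be such a tree, let $D$ be $T$-free, and take the subtrees $T_i$ from Lemma 11. Put $R_0=V(D)$. For $i=0,\dots,p-1$, apply Lemma 10 to $D[R_i]$, with no marks and with the words of the $t_i$ twigs removed from $T_i$. Add empty words so that the number of words is a power of two less than $2t_i$. Call the resulting partition $S_i\cup B_i^+\cup B_i^-\cup R_{i+1}$.

With no marks, all routes are finished. So a copy of $T_{i+1}$ in $D[R_{i+1}]$ would extend to a copy of $T_i$ in $D[R_i]$. By induction, each $D[R_i]$ is $T_i$-free, and hence $R_p=\varnothing$. Put $B=\bigcup_i(B_i^+\cup B_i^-)$. By Lemmas 10 and 11,
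$$\chi(D)\le\chi(B)+\sum_i\chi(S_i)\le\chi(B)+O(k\log(2\ell)). \tag{6}$$

It remains to colour $B$. Each $B_i^s$ is $8t_i$-sparse. Given $X\subseteq B$, a sign $\sigma$ and an integer $\theta>\ell/4$, apply Lemma 9 to each set $X\cap B_i^s$ and take the union of the results. This gives $Z\subseteq X$ such that every vertex of $X\setminus Z$ has at least $\theta$ $\sigma$-neighbours in $Z$, and
$$\chi(Z)\le\sum_i4(8t_i+\theta)=O(\theta\log(2\ell)). \tag{7}$$

Start with $X=B$ and $T'=T$, so that $D[X]$ is $T'$-free. While $T'$ has more than $\ell/2$ leaves, it has $\theta>\ell/4$ leaves of one sign $\sigma$. Delete these leaves from $T'$, and delete the corresponding set $Z$ from $X$. The new $D[X]$ does not contain the new $T'$, since otherwise the $\theta$ leaves could be embedded greedily in $Z$.

At the end, $\chi(X)\le m(k,\lfloor\ell/2\rfloor)$. The values of $\theta$ sum to at most $k$. So (7) gives
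$$\chi(B)\le m(k,\lfloor\ell/2\rfloor)+O(k\log(2\ell)).$$
Together with (6), this proves (5). Iterating (5) gives $m(k,\ell)=O(k\log^2(2\ell))$.

Finally, let $T$ be any oriented tree with $k$ arcs. Lemma 6 with $\varepsilon=1$ gives a subtree $T'$ with $O(\log k)$ leaves and $m(T)\le m(T')+4k$. Therefore $m(T)=O(k(\log\log k)^2)$. ∎
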